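\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\actson}{\curvearrowright}
\newcommand{\betti}{\beta_1^{(2)}}

\begin{document}

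\begin{center}
{\boldmath\LARGE\bf Nonsingular Bernoulli actions with arbitrary marginals:\vspace{0.5ex}\\ ergodicity, $L^2$-Betti numbers and associated flows}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every conservative nonsingular Bernoulli action of an infinite amenable group is weakly mixing, with no assumption on the base space or the marginal measures. We show that the dichotomy between dissipativity and weak mixing for Bernoulli actions characterizes the groups with vanishing first $L^2$-Betti number. For the free group $\F_\infty$, we construct conservative Bernoulli actions that are not ergodic and we realize every ergodic flow as the associated flow of a Bernoulli action with base space $\{0,1\}$. In particular, every injective factor of type II$_\infty$ or III is a Bernoulli crossed product.
\end{abstract}

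\section{Introduction}

A countably infinite group $G$ and a family $(\mu_g)_{g \in G}$ of equivalent probability measures on a standard Borel space $X_0$ give rise to the Bernoulli action
\begin{equation}\label{eq.bernoulli}
G \actson (X,\mu) = \prod_{g \in G} (X_0,\mu_g) : (g \cdot x)_h = x_{g^{-1}h} \; .
\end{equation}
Kakutani's theorem \cite{Kak48} tells us exactly when this action is nonsingular. The two basic problems are then to decide when it is ergodic and to describe which Krieger types and associated flows occur.

For the first problem, the known results take the form of a dichotomy: the action is either dissipative or weakly mixing. For a finite base space and marginals that stay away from zero, this was proven in \cite{Kos18,Dan18}, ultimately for all amenable groups. In \cite{BV20}, arbitrary base spaces are treated under the assumption that
\begin{equation}\label{eq.bounded}
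\sup_{g \in G} \Bigl| \log \frac{d\mu_g}{d\mu_e}(a) \Bigr| < +\infty \quad\text{for a.e.\ $a \in X_0$,}
\end{equation}
together with a growth condition when $G$ is nonamenable. The one-parameter families of \cite{Ber22} satisfy the dichotomy away from a critical parameter.

Theorems that cover all marginals were available in two cases: for abelian groups and $X_0 = \{0,1\}$ in \cite{BKV19}, and for $G = \Z$ and arbitrary $X_0$ in \cite{BV21}. For these groups, the right shift is automatically nonsingular. The method of \cite{BKV19} extends to amenable groups if this is added as a hypothesis. By \cite{AK26}, that hypothesis fails for some conservative Bernoulli action of every amenable group with an infinite conjugacy class, for instance the Heisenberg group.

Our first main result determines for which groups the dichotomy holds in full generality. The answer is given by the first $L^2$-Betti number $\betti(G)$, which is zero for all infinite amenable groups.

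\begin{letterthm}\label{thmA}
For a countably infinite group $G$, the following are equivalent.
\begin{enumerate}
\item We have $\betti(G) = 0$.
\item For every nonsingular Bernoulli action \eqref{eq.bernoulli}, there is a Borel set $C_0 \subset X_0$ such that the conservative part of the action equals $C_0^G$, up to measure zero. If $\mu(C_0^G) > 0$, the action $G \actson C_0^G$ is weakly mixing.
\item Every nonsingular Bernoulli action \eqref{eq.bernoulli} with $X_0 = \{0,1\}$ and $\mu$ nonatomic is either dissipative or weakly mixing.
\end{enumerate}
\end{letterthm}

So for a nonatomic nonsingular Bernoulli action of an amenable group, conservativeness, ergodicity and weak mixing are the same property. The set $C_0$ in point~2 cannot be avoided: a symbol $a$ with $0 < \sum_g \mu_g(a) < +\infty$ occurs finitely many times in a.e.\ $x$, and the action is dissipative where it does occur. For $G = \Z$, point~2 is the ergodicity statement of \cite[Theorem A]{BV21}.

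We next turn to the second problem. By \cite{BV20}, every infinite amenable group has Bernoulli actions of all Krieger types. Several results show that there are nevertheless restrictions. Bernoulli shifts of $\Z$ on two symbols are never of type II$_\infty$ \cite{BKV19}. The associated flow of any ergodic Bernoulli shift of $\Z$ is infinitely divisible, so that some injective factors do not arise from Bernoulli shifts \cite{BV21}. Free groups have Bernoulli actions of type III$_\lambda$ for all $\lambda \in (0,1]$ \cite{VW17}, but for nonamenable groups, the hypotheses of \cite{BV20} exclude types II$_\infty$ and III$_0$. We prove that no restriction of this kind holds for all groups.

\begin{letterthm}\label{thmB}
Let $G = \F_\infty$ be the free group of countably infinite rank. Every ergodic flow is the associated flow of an essentially free, ergodic, nonsingular Bernoulli action $G \actson (X,\mu) = \prod_{g \in G} (\{0,1\},\mu_g)$ whose orbit equivalence relation is hyperfinite.

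Every injective factor with separable predual of type II$_\infty$ or III is isomorphic to the crossed product $L^\infty(X,\mu) \rtimes G$ by such an action.
\end{letterthm}

The counterexamples in Theorem \ref{thmA} are partly conservative and partly dissipative. The construction behind Theorem \ref{thmB} shows that ergodicity can fail even when there is no dissipative part.

\begin{letterthm}\label{thmC}
The group $\F_\infty$ admits an essentially free, conservative, nonsingular Bernoulli action with base space $\{0,1\}$ that is not ergodic. Its space of ergodic components can be taken to be nonatomic.
\end{letterthm}

Our proofs of Theorems \ref{thmB} and \ref{thmC} need infinitely many free generators. We do not know if either statement holds for $\F_2$.

We conclude with an outline of the proofs. For amenable $G$, we first show that $G$-invariant functions on the conservative part are invariant under finite permutations of the coordinates. This strategy originates in \cite{Kos18,Dan18,BKV19}, and we use the ergodic averages of \cite{BKV19}. There are two new ingredients. The first is a Poincar\'{e} inequality, proven in Section \ref{sec.poincare} by means of the trace on the group von Neumann algebra. It implies that Kakutani's series for the right shift, which may diverge, converges after inserting an exponential weight. A qualitative precursor is the theorem of Peterson and Thom \cite{PT11} that unbounded $\ell^2$-cocycles are proper when $\betti(G) = 0$. The weighted estimate is too weak to discard the group elements that behave badly at a given pair of coordinates, but it does discard those that behave badly at two disjoint pairs. The second ingredient is that this suffices, because the remaining bad behaviour would mark a finite subset of $G$ in an equivariant way. We finish with a version of the zero-one law of Aldous and Pitman \cite{AP77}.

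When $\betti(G) > 0$, we use $L^2$-cohomology to build marginals for which one finite pattern forces dissipativity, while spectral gap keeps the conservative part large. For $\F_\infty$, we allow some of the marginals to be Dirac measures and we add free generators one at a time. Each new generator identifies two prescribed cylinder sets and creates no other identification. In this way we can copy any Bratteli diagram into the orbit equivalence relation.

\section{Preliminaries}

\subsection{The conservative part of a nonsingular action}

Let $G \actson (X,\mu)$ be a nonsingular action of a countable group on a standard probability space. We write $\om(g,x) = (d(g^{-1}\mu)/d\mu)(x)$. After discarding a null set, $\om(gk,x) = \om(g,k \cdot x) \, \om(k,x)$ everywhere. We also have $\int F(g \cdot x) \, \om(g,x) \, d\mu(x) = \int F \, d\mu$ for all measurable $F \geq 0$. The \emph{conservative part} is the $G$-invariant set
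$$\cC = \Bigl\{ x \in X \Bigm| \sum_{g \in G} \om(g,x) = +\infty \Bigr\} \; .$$
The action is \emph{conservative} if $\cC$ is conull and \emph{dissipative} if $\cC$ is null. For essentially free actions, these are the usual notions (see \cite[Section 2.1]{BKV19}). The action is \emph{weakly mixing} if $G \actson X \times Y$ is ergodic for every ergodic probability measure preserving (pmp) action $G \actson (Y,\eta)$. The \emph{associated flow} is the action of $\R$ by translation on the invariant functions of the Maharam extension $g \cdot (x,t) = (g \cdot x, t + \log \om(g,x))$.

The following mass transport argument will be used several times.

\begin{lemma}\label{lem.no-finite-sets}
\begin{enumerate}
\item Let $M(x)$ be a measurable family of subsets of $G$ with $M(g \cdot x) = g M(x)$. For a.e.\ $x \in \cC$, the set $M(x)$ is empty or infinite.
\item Let $\Lambda(x)$ be a measurable family of simple graphs with vertex set $G$ and $\Lambda(g \cdot x) = g \Lambda(x)$. For a.e.\ $x \in \cC$, the graph $\Lambda(x)$ has either no edges or infinitely many pairwise disjoint edges.
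\end{enumerate}
\end{lemma}
\begin{proof}
1.\ Let $U$ be the set of $x$ such that $M(x)$ is finite and contains $e$. Then
$$\int_U \frac{1}{|M(x)|} \sum_{g \in G} \om(g,x) \, d\mu(x) = \int_{G \cdot U} \frac{1}{|M(x)|} \sum_{g \in G} 1_U(g^{-1} \cdot x) \, d\mu(x) \leq 1 \; .$$
So $U \cap \cC$ is null, and hence so is $G \cdot U \cap \cC$.

2.\ Let $M(x)$ be the set of vertices of infinite degree if there are any, and the set of nonisolated vertices otherwise. If $\Lambda(x)$ has an edge but no infinite family of disjoint edges, some finite set meets every edge. Then $M(x)$ is finite and nonempty, so that point~1 applies.
\end{proof}

\subsection{Nonsingular Bernoulli actions}

Given a Bernoulli action \eqref{eq.bernoulli}, we put $\nu = \mu_e$ and choose Borel versions $\xi_g : X_0 \to (0,+\infty)$ of $(d\mu_g/d\nu)^{1/2}$. These are unit vectors in $L^2(X_0,\nu)$. By \cite{Kak48}, the action is nonsingular if and only if
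\begin{equation}\label{eq.energy}
\cE(g) := \sum_{h \in G} \|\xi_{gh} - \xi_h\|^2 < +\infty \quad\text{for all $g \in G$.}
\end{equation}
In that case, for a.e.\ $x \in X$,
\begin{equation}\label{eq.RN}
\om(g,x)^{1/2} = \prod_{h \in G} \frac{\xi_{gh}(x_h)}{\xi_h(x_h)} \; , \quad\text{and}\quad \int_X (\om(g,x)^{1/2} - 1)^2 \, d\mu(x) \leq \cE(g) \; .
\end{equation}
When $\mu$ is nonatomic, the action is essentially free \cite[Lemma 2.2]{BKV19}. For $h \neq k$, we denote by $\si_{h,k}$ the nonsingular transformation of $X$ that flips the coordinates $x_h$ and $x_k$.

\subsection{\boldmath Dirichlet functions and the first $L^2$-Betti number}\label{sec.dirichlet}

For $u : G \to \R$, write $\cE_u(g) = \sum_{h \in G} |u(gh) - u(h)|^2$. Let $\cD(G)$ be the space of all $u$ with $\cE_u(g) < +\infty$ for every $g$. The quotient $\cD(G)/(\R 1 + \ell^2(G))$ is the cohomology group $H^1(G,\ell^2(G))$, with real coefficients. We use the following known results.
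\begin{itemize}
\item Infinite amenable groups satisfy $\betti(G) = 0$. If $G$ is finitely generated and amenable, then for every $u \in \cD(G)$ there are $u_n \in \ell^2(G)$ with $\cE_{u - u_n}(g) \to 0$ for all $g \in G$. See \cite{CG86,BeV97}.
\item If $G$ is nonamenable, then $\betti(G) = 0$ if and only if $\cD(G) = \R 1 + \ell^2(G)$. See \cite[Corollary 2.4]{PT11}.
\end{itemize}
For nonamenable $G$, we fix a finite set $\Sigma \subset G$ and $\kappa > 0$ such that
\begin{equation}\label{eq.gap}
\|u\|_2^2 \leq Q(u) := \kappa \sum_{s \in \Sigma} \cE_u(s) \quad\text{for all $u \in \ell^2(G)$.}
\end{equation}
The quadratic form $Q$ is defined on all of $\cD(G)$. Both $\cD(G)$ and $Q$ are invariant under right translations. Composing $u$ with a $1$-Lipschitz function preserves $\cD(G)$ and does not increase $Q$.

\section{A Poincar\'{e} inequality for amenable groups}\label{sec.poincare}

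The point of the next inequality is that its right hand side is an average over $R$, while its left hand side is a sum. No F{\o}lner condition is imposed on $R$.

\begin{proposition}\label{prop.poincare}
Let $G$ be a countable amenable group and $g \mapsto \xi_g$ a map from $G$ to a separable real Hilbert space satisfying \eqref{eq.energy}. For every nonempty finite set $R \subset G$,
$$\sum_{g \in R} \|\xi_g - \overline{\xi}\|^2 \leq \frac{2}{|R|} \sum_{g \in R} \cE(g) \; , \quad\text{where}\quad \overline{\xi} = \frac{1}{|R|} \sum_{g \in R} \xi_g \; .$$
\end{proposition}
\begin{proof}
Summing over an orthonormal basis, it is enough to consider a scalar function $u \in \cD(G)$. Restricting $u$ to the subgroup generated by $R$ can only decrease the right hand side, so we may take $G$ finitely generated. If $\cE_{u - u_n}(g) \to 0$ for all $g$, then $u_n(g) - u_n(e) \to u(g) - u(e)$ and $\cE_{u_n}(g) \to \cE_u(g)$. By Section \ref{sec.dirichlet}, we may thus assume that $u \in \ell^2(G)$.

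Define the unitaries $U_g$ on $\ell^2(G)$ by $(U_g v)(h) = v(gh)$. On the von Neumann algebra that they generate, $\tau(b) = \langle b \delta_e, \delta_e \rangle$ is a trace. Put
$$T = \frac{1}{|R|} \sum_{g \in R} U_g \quad\text{and}\quad \Delta = \frac{1}{|R|} \sum_{g \in R} (U_g - T)^* (U_g - T) = 1 - T^* T \; .$$
Then $\tau(T^* T) = |R|^{-1}$. Since $Tu$ is the barycenter of the vectors $U_g u$, we have
\begin{equation}\label{eq.barycenter}
\langle \Delta u, u \rangle \leq \frac{1}{|R|} \sum_{g \in R} \|U_g u - u\|_2^2 = \frac{1}{|R|} \sum_{g \in R} \cE_u(g) \; .
\end{equation}
Let $(a_g)_{g \in R}$ be real numbers with $\sum_g a_g = 0$ and $\sum_g a_g^2 = 1$, and write
$$A = \sum_{g \in R} a_g U_g = \sum_{g \in R} a_g (U_g - T) \; .$$
The first expression gives $\tau(A A^*) = 1$. The second one and the Cauchy-Schwarz inequality give $A^* A \leq |R| \Delta$. For $\eps > 0$, the operator $b = (\Delta + \eps)^{-1} T^* T$ is positive and $(\Delta + \eps)^{-1} \leq 1 + b$. Using the trace property,
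$$\tau(A (\Delta + \eps)^{-1} A^*) \leq 1 + \tau(b^{1/2} A^* A \, b^{1/2}) \leq 1 + |R| \, \tau(b \Delta) \leq 1 + |R| \, \tau(T^* T) = 2 \; .$$
It follows that
$$\Bigl| \sum_{g \in R} a_g u(g) \Bigr|^2 = |\langle u, A^* \delta_e \rangle|^2 \leq \langle (\Delta + \eps) u, u \rangle \; \tau(A (\Delta + \eps)^{-1} A^*) \leq 2 \, \langle (\Delta + \eps) u, u \rangle \; .$$
We let $\eps \to 0$, take the supremum over all $(a_g)$ and use \eqref{eq.barycenter}.
\end{proof}

\begin{corollary}\label{cor.right}
In the setting of Proposition \ref{prop.poincare}, we have for all $h,k \in G$,
$$\sum_{g \in G} \exp(-\cE(g)/2) \, \|\xi_{gh} - \xi_{gk}\|^2 < +\infty \; .$$
\end{corollary}
\begin{proof}
By the triangle inequality, $\cE(gh) \leq 2\cE(g) + 2\cE(h)$. Let $R$ be a nonempty finite set on which $\cE \leq n$. Applying Proposition \ref{prop.poincare} to $Rh \cup Rk$, we find
$$\sum_{g \in R} \|\xi_{gh} - \xi_{gk}\|^2 \leq 4 \sum_{l \in Rh \cup Rk} \|\xi_l - \overline{\xi}\|^2 \leq 16 \, (n + \cE(h) + \cE(k)) \; .$$
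The same bound then holds for the sum over all $g$ with $n-1 \leq \cE(g) \leq n$. Multiply by $\exp(-(n-1)/2)$ and sum over $n \geq 1$.
\end{proof}

\section{Ergodicity of nonsingular Bernoulli actions of amenable groups}

In this section we prove the main part of Theorem \ref{thmA}.

\begin{theorem}\label{thm.amenable}
Let $G$ be an infinite amenable group and $G \actson (X,\mu) = \prod_{g \in G} (X_0,\mu_g)$ a nonsingular Bernoulli action that is not dissipative. There is a Borel set $C_0 \subset X_0$ such that $\cC = C_0^G$ up to measure zero, and $G \actson C_0^G$ is weakly mixing.
\end{theorem}

We fix such an action for the rest of the section. Given $h \neq k$ in $G$, we say that a family $(B_g)_{g \in G}$ of Borel subsets of $X_0 \times X_0$ is \emph{$(h,k)$-thin} if
$$\sum_{g \in G} \exp(-\cE(g)/2) \, \beta_g^2 < +\infty \; , \quad\text{where}\quad \beta_g = \int_{B_g} \xi_{gh}(a) \, \xi_{gk}(b) \, d\nu(a) \, d\nu(b) \; .$$

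\begin{lemma}\label{lem.thin}
Let $h,k,h',k' \in G$ be distinct. Let $(B_g)$ be $(h,k)$-thin and let $(B'_g)$ be $(h',k')$-thin. Write $I(x) = \{ g \in G \mid (x_h,x_k) \in B_g \;\text{and}\; (x_{h'},x_{k'}) \in B'_g \}$. Then $\sum_{g \in I(x)} \om(g,x) < +\infty$ for a.e.\ $x \in X$.
\end{lemma}
\begin{proof}
Put $A = \{h,k,h',k'\}$. The measure $\mu' = \nu^A \times \prod_{l \notin A} \mu_l$ is equivalent with $\mu$. By \eqref{eq.RN} and Fatou's lemma,
$$\int_{\{x \mid g \in I(x)\}} \om(g,x)^{1/2} \prod_{l \in A} \xi_l(x_l) \; d\mu'(x) \leq \beta_g \, \beta'_g \, \prod_{l \notin A} \langle \xi_{gl}, \xi_l \rangle \leq \beta_g \, \beta'_g \, \exp(4 - \cE(g)/2) \; ,$$
where we used that $0 \leq \langle \xi_{gl},\xi_l \rangle = 1 - \frac{1}{2}\|\xi_{gl} - \xi_l\|^2$. By the Cauchy-Schwarz inequality, the right hand side is summable over $g$. So $\sum_{g \in I(x)} \om(g,x)^{1/2}$ is finite a.e., and the lemma follows.
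\end{proof}

\begin{lemma}\label{lem.permutation}
Let $\si = \si_{h,k}$ be a flip. Then $\si(\cC) = \cC$ up to measure zero. If $G \actson (Y,\eta)$ is a pmp action and $F \in L^\infty(X \times Y)$ is $G$-invariant, then $F(\si(x),y) = F(x,y)$ for a.e.\ $(x,y) \in \cC \times Y$.
\end{lemma}
\begin{proof}
The Radon-Nikodym derivative of $\si_{h,k}$ is
$$r(h,k,x) = \Bigl( \frac{\xi_h(x_k) \, \xi_k(x_h)}{\xi_h(x_h) \, \xi_k(x_k)} \Bigr)^2 \; ,$$
and by \eqref{eq.RN},
\begin{equation}\label{eq.flip}
\om(g,\si_{h,k}(x)) = \om(g,x) \, r(gh,gk,g \cdot x) \, r(h,k,x)^{-1} \; .
\end{equation}
Define $L(h,k,x) = \{ g \in G \mid r(gh,gk,g \cdot x) \notin [1/4,4] \}$. This set does not change if we exchange $h$ and $k$, or if we replace $x$ by $\si_{h,k}(x)$. Also, $L(sh,sk,s \cdot x) = L(h,k,x) s^{-1}$ for all $s \in G$.

The condition $g \in L(h,k,x)$ is of the form $(x_h,x_k) \in B_g$, and on $B_g$ we have
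$$\xi_{gh} \otimes \xi_{gk} \leq 2 \, |\xi_{gh} \otimes \xi_{gk} - \xi_{gk} \otimes \xi_{gh}| \; .$$
Hence $\beta_g \leq 4 \|\xi_{gh} - \xi_{gk}\|$. By Corollary \ref{cor.right}, the family $(B_g)$ is $(h,k)$-thin. So by Lemma \ref{lem.thin},
\begin{equation}\label{eq.two-pairs}
\sum_{g \in L(h,k,x) \cap L(h',k',x)} \om(g,x) < +\infty \quad\text{for a.e.\ $x$, whenever $\{h,k\} \cap \{h',k'\} = \emptyset$.}
\end{equation}

We now recall the averages of \cite[Section 4]{BKV19}. Let $\cF_n \subset G$ be a left F{\o}lner sequence. For $u \in G$, let $\rho^x_{n,u}$ be the probability measure on $\cF_n u^{-1}$ that is proportional to $\om(\cdot,x)$, and put
$$q_n^x = \frac{1}{|\cF_n|} \sum_{u \in \cF_n} \rho^x_{n,u} \; .$$
The cocycle identity says that $\rho^{s \cdot x}_{n,su}(g s^{-1}) = \rho^x_{n,u}(g)$. We need three properties.
\begin{itemize}
\item[(a)] We have $q_n^x(g) = \om(g,x) \, q_n^{g \cdot x}(g^{-1})$. Indeed, for every $u$ with $u, gu \in \cF_n$, we have $\rho^x_{n,u}(g) = \om(g,x) \rho^x_{n,u}(e) = \om(g,x) \rho^{g \cdot x}_{n,gu}(g^{-1})$. As a consequence, for all measurable $H \geq 0$,
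$$\int_{X \times Y} \sum_{g \in G} q_n^x(g) \, H(g \cdot x,g \cdot y) \, d\mu(x) \, d\eta(y) = \int_{X \times Y} H \, d\mu \, d\eta \; .$$
\item[(b)] For all $L \subset G$ and $s \in G$, we have $|q_n^{s \cdot x}(L s^{-1}) - q_n^x(L)| \leq |s\cF_n \vartriangle \cF_n| / |\cF_n|$.
\item[(c)] If $x \in \cC$ and $\sum_{g \in L} \om(g,x) < +\infty$, then $q_n^x(L) \to 0$. Indeed, take a finite set $K \subset G$ with $\sum_{g \in K} \om(g,x)$ large. The proportion of $u \in \cF_n$ with $K \subset \cF_n u^{-1}$ tends to $1$, and for these $u$ we have $\rho^x_{n,u}(L) \leq \sum_{g \in L} \om(g,x) / \sum_{g \in K} \om(g,x)$.
\end{itemize}

Write $d_n(h,k,x) = q_n^x(L(h,k,x))$. After passing to a subsequence, $d_n(h,k,\cdot)$ has a weak$^*$ limit $d(h,k,\cdot) \in L^\infty(X)$ for all $h \neq k$. By (b), we have $d(sh,sk,s \cdot x) = d(h,k,x)$ a.e. Let $\{h_1,k_1\},\ldots,\{h_m,k_m\}$ be disjoint pairs and put $L_i = L(h_i,k_i,x)$. Then
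$$\sum_{i=1}^m d_n(h_i,k_i,x) \leq 1 + \sum_{i < j} q_n^x(L_i \cap L_j) \; .$$
By \eqref{eq.two-pairs} and (c), it follows that $\sum_i d(h_i,k_i,x) \leq 1$ for a.e.\ $x \in \cC$. So for every $\eps > 0$, the graph whose edges are the pairs $\{h,k\}$ with $d(h,k,x) > \eps$ has at most $1/\eps$ disjoint edges. By Lemma \ref{lem.no-finite-sets}, it has no edges at all. Thus $d = 0$ a.e.\ on $\cC$. Since $d_n \geq 0$, we have proven that
\begin{equation}\label{eq.density-zero}
\lim_{n \to +\infty} \int_\cC d_n(h,k,x) \, d\mu(x) = 0 \quad\text{for all $h \neq k$.}
\end{equation}

From now on, fix $h \neq k$ and drop them from the notation. If $x \in \cC$ and $\si(x) \notin \cC$, then \eqref{eq.flip} gives $\sum_{g \notin L(x)} \om(g,x) < +\infty$, so that $d_n(x) \to 1$ by (c). By \eqref{eq.density-zero}, such $x$ form a null set. Hence $\si(\cC) = \cC$.

Fix $n$, $u$ and $x$, and write $\rho = \rho^x_{n,u}$ and $\rho' = \rho^{\si(x)}_{n,u}$. By \eqref{eq.flip}, there is a constant $c > 0$ such that $(c/4)\rho \leq \rho' \leq 4c \rho$ outside $L(x)$. Outside $L(x)$, we therefore have $\min\{\rho,\rho'\} \geq \rho/4$ if $c \geq 1$, and $\min\{\rho,\rho'\} \geq \rho'/4$ if $c \leq 1$. In both cases, the total mass of $\min\{\rho,\rho'\}$ is at least $(1 - \rho(L(x)) - \rho'(L(x)))/4$. Averaging over $u$, the measure $m_n^x = \min\{q_n^x, q_n^{\si(x)}\}$ satisfies
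\begin{equation}\label{eq.overlap}
m_n^x(G) \geq \frac{1}{4} \bigl( 1 - d_n(x) - d_n(\si(x)) \bigr) \; .
\end{equation}

Let $H \in L^\infty(X \times Y)$ depend only on $y$ and finitely many coordinates of $x$. The points $g \cdot x$ and $g \cdot \si(x)$ can only differ in the coordinates $gh$ and $gk$. So there is a finite set $K \subset G$ such that $H(g \cdot x,g \cdot y) = H(g \cdot \si(x), g \cdot y)$ for all $g \notin K$. As $F$ is invariant, we get for $g \notin K$ that
$$|F(x,y) - F(\si(x),y)| \leq |F - H|(g \cdot x, g \cdot y) + |F-H|(g \cdot \si(x), g \cdot y) \; .$$
The measure $\mu'' = \min\{1,r\} \, \mu$ is $\si$-invariant, equivalent with $\mu$ and bounded above by $\mu$. We multiply the last inequality by $m_n^x(g)$, sum over $g \notin K$ and integrate. By (a),
$$\int_{\cC \times Y} |F(x,y) - F(\si(x),y)| \; m_n^x(G \setminus K) \, d\mu''(x) \, d\eta(y) \leq 2 \, \|F - H\|_1 \; .$$
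Letting $n \to +\infty$ and using (c), \eqref{eq.density-zero} and \eqref{eq.overlap}, we find that the integral of $|F(x,y) - F(\si(x),y)|$ over $\cC \times Y$ w.r.t.\ $\mu'' \times \eta$ is at most $8 \|F-H\|_1$. Since $\|F-H\|_1$ can be made arbitrarily small, the lemma is proven.
\end{proof}

Without \eqref{eq.bounded}, the finite permutations need not act ergodically on $X$. Their invariant functions are controlled by the symmetric Borel set
$$J = \Bigl\{ (a,b) \in X_0 \times X_0 \Bigm| \sum_{g \in G} \min\{\xi_g(a),\xi_g(b)\}^2 = +\infty \Bigr\} \; .$$
For finite $X_0$, this is the relation that appears in \cite{AP77}.

\begin{lemma}\label{lem.pairs}
For a.e.\ $x \in \cC$, we have $(x_h,x_k) \in J$ for all $h \neq k$.
\end{lemma}
\begin{proof}
Write $w_g(a,b) = \min\{\xi_g(a),\xi_g(b)\}$ and $B^N = \{ (a,b) \mid \sum_g w_g(a,b)^2 \leq N \}$. The function $\max\{\xi_g(a),\xi_g(b)\}$ has norm at most $\sqrt{2}$ in $L^2(\nu \times \nu)$. Therefore,
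\begin{align*}
\int_{B^N} \xi_{gh}(a) \, \xi_{gk}(b) \, d\nu(a) \, d\nu(b) &\leq \|\xi_{gh} - \xi_{gk}\| + \int_{B^N} \xi_{gh}(a) \, \xi_{gh}(b) \, d\nu(a) \, d\nu(b) \\
&\leq \|\xi_{gh} - \xi_{gk}\| + \sqrt{2} \, \|1_{B^N} \, w_{gh}\|_2 \; .
\end{align*}
Since $\sum_g \|1_{B^N} w_{gh}\|_2^2 \leq N$, Corollary \ref{cor.right} implies that the constant family $B^N$ is $(h,k)$-thin for all $h \neq k$. The sets $B^N$ increase to the complement of $J$. By Lemma \ref{lem.thin}, for a.e.\ $x \in \cC$, the graph whose edges are the pairs $\{h,k\}$ with $(x_h,x_k) \notin J$ does not contain two disjoint edges. By Lemma \ref{lem.no-finite-sets}, it has no edges.
\end{proof}

\begin{lemma}\label{lem.exchange}
Let $F \in L^\infty(X)$ be invariant under all flips. Fix $h \in G$ and write the elements of $X$ as $(a,z)$, where $a$ is the coordinate at $h$. Then $F(a,z) = F(b,z)$ for a.e.\ $z$ and $(\nu \times \nu)$-a.e.\ $(a,b) \in J$.
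\end{lemma}
\begin{proof}
Put $\zeta = \prod_{l \neq h} \mu_l$. We equip $X$ with the measure $\nu \times \zeta$, which is equivalent with $\mu$. Given $\eps > 0$, take a bounded function $H$ that only depends on the coordinates in a finite set $A \ni h$ and satisfies $\|F - H\|_2 < \eps$.

Let $K \subset G \setminus A$ be finite. With $w_l$ as in the previous proof, let $J_K$ be the set where $\sum_{l \in K} w_l^2 \geq 1$. For $l \in K$, define
$$\theta_l = 1_{J_K} \, \frac{w_l^2}{\sum_{l' \in K} w_{l'}^2} \quad\text{and}\quad \varphi_l(x) = \frac{\theta_l(x_h,x_l)}{\xi_l(x_l)^2} \in [0,1] \; .$$
Let $m_l$ be the measure on $X$ with density $\varphi_l$ w.r.t.\ $\nu \times \zeta$. It is the product of the symmetric measure $\theta_l \cdot (\nu \times \nu)$ in the coordinates $h,l$ and the original marginals elsewhere. So $m_l$ is invariant under $\si_{h,l}$. Conditionally on $x_h$, the functions $\varphi_l$ are independent and the sum of their means is at most $1$. Hence $\|\sum_{l \in K} \varphi_l\|_2^2 \leq 2$. Since $H$ does not depend on the coordinates in $K$ and $F \circ \si_{h,l} = F$, we obtain
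\begin{align*}
\int_{J_K} \int |H(a,z) - H(b,z)| \, d\zeta(z) \, d\nu(a) \, d\nu(b) &= \sum_{l \in K} \int_X |H - H \circ \si_{h,l}| \, dm_l \\
& \leq 2 \sum_{l \in K} \int_X |F - H| \, dm_l \leq 2\sqrt{2} \, \eps \; .
\end{align*}
When $K$ increases to $G \setminus A$, the sets $J_K$ increase to a set containing $J$. So the integral of $|F(a,z) - F(b,z)|$ over all $z$ and all $(a,b) \in J$ is at most $(2\sqrt{2} + 2)\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.amenable}]
In this proof, subsets of $X_0$ are considered up to $\nu$-null sets. Write $J_a = \{ b \mid (a,b) \in J\}$. Let $\cC_h(x)$ be the set of $a \in X_0$ such that replacing $x_h$ by $a$ produces a point of $\cC$. For a.e.\ $x \in \cC$ and all $h \neq k$,
$$J_{x_h} \subset \cC_h(x) \subset J_{x_k} \; .$$
The first inclusion follows from Lemmas \ref{lem.permutation} and \ref{lem.exchange} applied to $1_\cC$. The second one follows from Lemma \ref{lem.pairs} and Fubini's theorem. So for a.e.\ $x \in \cC$, all the sets $J_{x_h}$ and $\cC_h(x)$, $h \in G$, coincide.

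The map $a \mapsto J_a$ is measurable, with values in the separable measure algebra of $(X_0,\nu)$. The value taken by $J_{x_h}$ for all but finitely many $h$, when there is such a value, is a tail measurable function of $x$. By Kolmogorov's zero-one law, there is thus a fixed Borel set $C_0 \subset X_0$ with
\begin{equation}\label{eq.C0}
J_{x_h} = \cC_h(x) = C_0 \quad\text{for a.e.\ $x \in \cC$ and all $h \in G$.}
\end{equation}
Since $\cC_h(x)$ does not depend on $x_h$, it follows that for a.e.\ $x \in X$, the set $\cC_h(x)$ is either null or equal to $C_0$. So $\cC \subset C_0^G$, and the restriction of $1_\cC$ to $C_0^G$ is essentially independent of each single coordinate. The normalized restriction of $\mu$ to $C_0^G$ is a product measure and $\mu(\cC) > 0$. By the zero-one law, $\cC = C_0^G$. Now \eqref{eq.C0} says that $(a,b) \in J$ for a.e.\ $(a,b) \in C_0 \times C_0$.

Finally, let $G \actson (Y,\eta)$ be an ergodic pmp action and let $F \in L^\infty(X \times Y)$ be an invariant function supported on $\cC \times Y$. By Lemma \ref{lem.permutation}, for a.e.\ $y$, the function $F(\cdot,y)$ is invariant under all flips. By Lemma \ref{lem.exchange}, its restriction to $C_0^G$ is essentially independent of each coordinate, and hence constant. So on $C_0^G \times Y$, we can view $F$ as an invariant function of $y$, which must be constant.
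\end{proof}

\section{Nonsingular Bernoulli actions of nonamenable groups}

We complete the proof of Theorem \ref{thmA}, using the notation of Section \ref{sec.dirichlet}. We start with the construction of counterexamples.

\begin{lemma}\label{lem.phi}
Assume that $\betti(G) > 0$. There exist a function $\phi : G \to [0,1]$ in $\cD(G) \setminus \ell^2(G)$ and a finite set $A \subset G$ such that $\prod_{h \in A} \phi(gh) = 0$ for every $g \in G$.
\end{lemma}
\begin{proof}
The group $G$ is nonamenable and there is a $u \in \cD(G)$ outside $\R 1 + \ell^2(G)$. We may assume that $u$ is bounded. Indeed, suppose that each truncation $\max\{-N,\min\{u,N\}\}$ is the sum of a constant and a function $v_N \in \ell^2(G)$. Then $\|v_N\|_\infty^2 \leq Q(u)$ by \eqref{eq.gap}. So $u$ is bounded and equals one of its truncations, which is absurd.

For $s \in G$, define $w_s(g) = u(g) - u(gs)$. We claim that some $w_s$ does not belong to $\ell^2(G)$; this also follows from the result of Vaes in \cite[Theorem 1.1]{AK26}. Otherwise, $s \mapsto w_s$ is a $1$-cocycle for the right regular representation, and $\|w_s\|_2^2 \leq Q(w_s) \leq 4 Q(u)$. A bounded cocycle is a coboundary. So $u - v$ is right invariant, hence constant, for some $v \in \ell^2(G)$. This contradiction proves the claim.

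Replacing $u$ by $-u$ if needed, we fix $s$ such that the positive part $(w_s)_+$ is not square summable. Then $(w_s - \delta)_+ \notin \ell^2(G)$ for some $\delta > 0$, since otherwise \eqref{eq.gap} gives $\|(w_s - \delta)_+\|_2^2 \leq Q(w_s)$ for all $\delta > 0$. Let $\phi$ be a positive multiple of $(w_s - \delta)_+$ with values in $[0,1]$. Take $n \geq 2\|u\|_\infty / \delta$ and $A = \{e,s,\ldots,s^{n-1}\}$. If $\phi(gh) > 0$ for all $h \in A$, then $u(g) - u(gs^n) > n \delta \geq 2 \|u\|_\infty$, which is impossible.
\end{proof}

\begin{proposition}\label{prop.mixed}
If $\betti(G) > 0$, there is a nonsingular Bernoulli action of $G$ with base space $\{0,1\}$ such that $\mu$ is nonatomic and $0 < \mu(\cC) < 1$.
\end{proposition}
\begin{proof}
Take $\phi$ and $A$ as in Lemma \ref{lem.phi}, take $v : G \to (0,1]$ in $\ell^2(G)$ and put $\psi = \phi + v$. For $0 < \eps \leq 1/8$, define
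$$\mu_g(1) = \eps \, \psi(g)^2 \in (0,1/2] \; .$$
For $a,b \in [0,1/2]$, we have $|\sqrt{1-a} - \sqrt{1-b}| \leq |\sqrt{a} - \sqrt{b}|$. Hence $\cE(g) \leq 2 \eps \, \cE_\psi(g)$ and the Bernoulli action is nonsingular. Since $\sum_g \mu_g(1) = +\infty$, the measure $\mu$ is nonatomic.

The set $U = \{ x \mid x_h = 1 \;\text{for all}\; h \in A\}$ has positive measure. For every $g$, there is an $h \in A$ with $\phi(gh) = 0$. So,
$$\int_U \sum_{g \in G} \om(g,x) \, d\mu(x) = \sum_{g \in G} \prod_{h \in A} \mu_{gh}(1) \leq \eps \, |A| \, \|v\|_2^2 < +\infty \; .$$
Thus $U \cap \cC$ is null and $\mu(\cC) < 1$.

To see that $\cC$ is large, we use a spectral gap argument in the spirit of \cite{VW17,AIM19}. For $x \notin \cC$, write $Z(x) = \sum_g \om(g,x)$ and consider the unit vector $v_x \in \ell^2(G)$ given by $v_x(g)^2 = \om(g,x)/Z(x) = Z(g \cdot x)^{-1}$ and $v_x \geq 0$. Put $H(x) = \kappa \sum_{s \in \Sigma} (\om(s,x)^{1/2} - 1)^2$. Since $v_x(sg) = v_x(g) \, \om(s,g \cdot x)^{1/2}$, it follows from \eqref{eq.gap} that
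$$1 \leq Q(v_x) = \sum_{g \in G} \frac{H(g \cdot x)}{Z(g \cdot x)} \; .$$
The integral of the right hand side over $X \setminus \cC$ equals $\int_{X \setminus \cC} H \, d\mu$. By \eqref{eq.RN},
$$\mu(X \setminus \cC) \leq \kappa \sum_{s \in \Sigma} \cE(s) \leq 2 \eps \, Q(\psi) \; .$$
So $\mu(\cC) > 0$ when $\eps$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
$1 \Rightarrow 2$. If $G$ is amenable, we apply Theorem \ref{thm.amenable}, taking $C_0 = \emptyset$ in the dissipative case. Assume that $G$ is nonamenable. Let $u_i(g)$ be the coordinates of $\xi_g$ in an orthonormal basis of the real Hilbert space $L^2(X_0,\nu)$. Each $u_i$ is the sum of a constant and a function $v_i \in \ell^2(G)$, and
$$\sum_i \|v_i\|_2^2 \leq \sum_i Q(u_i) = \kappa \sum_{s \in \Sigma} \cE(s) < +\infty \; .$$
So there is a $\xi \in L^2(X_0,\nu)$ with $\sum_g \|\xi_g - \xi\|^2 < +\infty$. It is a nonnegative unit vector. Put $C_0 = \{a \mid \xi(a) > 0\}$. Then $\sum_g \mu_g(X_0 \setminus C_0) < +\infty$. So the set $\{h \mid x_h \notin C_0\}$ is finite for a.e.\ $x$, and $\cC \subset C_0^G$ by Lemma \ref{lem.no-finite-sets}. By Kakutani's theorem, the restriction of $\mu$ to $C_0^G$ is equivalent with $(\xi^2 \nu)^G$. So $G \actson C_0^G$ is a pmp Bernoulli action, up to a change of measure, and it is conservative and weakly mixing.

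$2 \Rightarrow 3$. If $C_0 \neq \{0,1\}$, then $C_0^G$ contains at most one point and the action is dissipative. If $C_0 = \{0,1\}$, the action is weakly mixing.

$3 \Rightarrow 1$. The action in Proposition \ref{prop.mixed} is neither dissipative nor ergodic.
\end{proof}

\section{\boldmath Nonsingular Bernoulli actions of $\F_\infty$}

A \emph{Bratteli diagram} consists of nonempty finite sets of vertices $V_n$, $n \geq 0$, with $|V_0| = 1$, finite sets of edges $E_n$, $n \geq 1$, and surjective source and range maps $s : E_n \to V_{n-1}$ and $r : E_n \to V_n$. \emph{Transition probabilities} are numbers $q(f) > 0$, one for each edge $f$, with $\sum_{s(f) = v} q(f) = 1$ for every vertex $v$. They define a Markov measure on the space of infinite paths starting in $V_0$. Two paths are equivalent for the \emph{tail relation} if they share all but finitely many edges.

We deduce Theorems \ref{thmB} and \ref{thmC} from the following result.

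\begin{theorem}\label{thm.bratteli}
Let $\cT$ be the tail relation of a Bratteli diagram with rational transition probabilities and let $G = \F_\infty$. There exist a nonsingular Bernoulli action $G \actson (X,\mu) = \prod_{g \in G}(\{0,1\},\mu_g)$ with $\mu$ nonatomic, a Borel set $S \subset X$ with $G \cdot S$ conull, and integers $k_n \geq 2$ with the following property. The restriction of the orbit equivalence relation to $(S,\mu(\,\cdot \mid S))$ is isomorphic with $\cT \times \cT_0$ by a measure preserving map, where $\cT_0$ is the tail relation on $\prod_n \{1,\ldots,k_n\}$ with the product of the uniform measures.
\end{theorem}

\subsection{Boxes and free products}

Let $\Gamma$ be a free group with a given basis. A \emph{profile} is a function $p : \Gamma \to [0,1] \cap \Q$ such that for every $g \in \Gamma$, we have $p(gh) = p(h)$ for all but finitely many $h$. We denote by $P$ the product measure on $\{0,1\}^\Gamma$ under which $x_h = 1$ has probability $p(h)$, and by $S = \prod_h S_h$ its support. Note that $S_h$ is a singleton when $p(h) \in \{0,1\}$.

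A \emph{box} is a nonempty set $B = \prod_h B_h \subset \{0,1\}^\Gamma$ with $B_h = S_h$ for all but finitely many $h$. Translates of boxes are boxes, any two boxes lie in a common box, and the difference of two boxes is a finite disjoint union of boxes. We call $p$ \emph{proper} if for every box $B$, there are only finitely many $g \in \Gamma$ with $g \cdot B \cap B \neq \emptyset$. A finite family $\cB$ of boxes is \emph{independent} if the sets $g \cdot B$, indexed by $(g,B) \in \Gamma \times \cB$, are pairwise disjoint. We write $\Gamma \cdot \cB$ for their union.

\begin{lemma}\label{lem.complete}
Let $p$ be proper, $\cB$ an independent family and $K$ a box. Then $\cB$ can be enlarged to an independent family $\cB'$ with $K \subset \Gamma \cdot \cB'$.
\end{lemma}
\begin{proof}
Since $p$ is proper and $\Gamma$ is torsion free, every $x \in K$ has trivial stabilizer. By properness, we can fix finitely many coordinates of $x$ and get a box $W$ with $x \in W \subset K$ and $g \cdot W \cap W = \emptyset$ for all $g \neq e$. Such boxes are open in the compact set $K$, so finitely many of them cover $K$. We treat these one after the other. Only finitely many translates of members of $\cB$ meet $W$. So $W \setminus \Gamma \cdot \cB$ is a finite disjoint union of boxes, and adding them to $\cB$ keeps the family independent.
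\end{proof}

We now describe how to add a generator. Let $p$ be a proper profile on $\Gamma$. Let $p^+,p^- : \Gamma \to [0,1] \cap \Q$ agree with $p$ outside a finite set. Denote by $P^\pm$ the corresponding product measures and by $B^\pm$ their supports. Assume that the boxes $B^+$ and $B^-$ form an independent pair. Put $\Gamma' = \Gamma * \langle t \rangle$. Every element of $\Gamma' \setminus \Gamma$ is uniquely of the form $uh$, where $h \in \Gamma$ and the reduced word $u$ ends with $t$ or $t^{-1}$. We extend $p$ to $\Gamma'$ by
\begin{equation}\label{eq.extend}
p(uh) = \begin{cases} p^+(h) &\text{if $u$ ends with $t$,}\\ p^-(h) &\text{if $u$ ends with $t^{-1}$.} \end{cases}
\end{equation}
Marginals that are determined by the end of a reduced word also appear in \cite[Section 7]{VW17}.

We have $p(al) = p(l)$ for all $a \in \Gamma$ and $l \in \Gamma' \setminus \Gamma$. We identify each box $B$ for $\Gamma$ with $B \times \prod_{l \in \Gamma' \setminus \Gamma} S_l$, and we extend measures on $B$ by using the marginals given by $p$ in the new coordinates. These identifications are $\Gamma$-equivariant and they identify $S$ and $P$ with their counterparts for $\Gamma'$.

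\begin{lemma}\label{lem.glue}
\begin{enumerate}
\item We have $t \cdot B^+ = B^-$, and $t$ maps $P^+$ to $P^-$.
\item The extension \eqref{eq.extend} is a proper profile on $\Gamma'$.
\item If $B^+,B^-,D_1,\ldots,D_m$ are independent for $\Gamma$, then $B^-,D_1,\ldots,D_m$ are independent for $\Gamma'$.
\item There is a box for $\Gamma'$ that is not contained in $\Gamma' \cdot S$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ Extend $p^\pm$ to $\Gamma'$ by the values of $p$. Then $p^-(tl) = p^+(l)$ for all $l \in \Gamma'$. This follows from \eqref{eq.extend} by considering separately $l \in \Gamma$, $l \in t^{-1}\Gamma$ and all other $l$. It proves point~1 and shows that $p$ is a profile on $\Gamma'$.

For the other points, we need some notation. Given $x \in \{0,1\}^{\Gamma'}$ and $u \in \Gamma'$, define $x^u \in \{0,1\}^\Gamma$ by $x^u_h = x_{uh}$. We say that $x$ is \emph{regular} on the coset $u\Gamma$ if $x_l \in S_l$ for all $l \in u\Gamma$. When $u$ ends with $t^\eps$, $\eps = \pm$, this means that $x^u \in B^\eps$.

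Write $g \in \Gamma'$ in normal form $g = a_k t^{\eps_k} a_{k-1} \cdots a_1 t^{\eps_1} a_0$, where $a_i \in \Gamma$ and where $a_i \neq e$ whenever $0 < i < k$ and $\eps_{i+1} = -\eps_i$. For $0 \leq i \leq k$, put
$$u_i = (t^{\eps_i} a_{i-1} \cdots t^{\eps_1} a_0)^{-1} \quad\text{and}\quad v_i = a_k t^{\eps_k} \cdots a_{i+1} t^{\eps_{i+1}} \; ,$$
with $u_0 = v_k = e$. The cosets $u_i\Gamma$ are distinct, and so are the cosets $v_i \Gamma$. Since $g = v_i a_i u_i^{-1}$, we have
\begin{equation}\label{eq.local}
(g \cdot x)^{v_i} = a_i \cdot x^{u_i} \; .
\end{equation}
We claim that for $0 < i < k$, it is impossible that $x$ is regular on $u_i\Gamma$ and $g \cdot x$ is regular on $v_i\Gamma$. Otherwise, $x^{u_i} \in B^{-\eps_i}$ and $a_i \cdot x^{u_i} \in B^{\eps_{i+1}}$. By independence, $a_i = e$ and $\eps_{i+1} = -\eps_i$, which contradicts the normal form.

2.\ Let $K'$ be a box for $\Gamma'$. There are $N < +\infty$ cosets outside of which all points of $K'$ are regular. So there is a box $K$ for $\Gamma$ that contains $x^u$ whenever $x \in K'$ and $u$ is trivial or ends with $t^{\pm 1}$. Assume that $x$ and $g \cdot x$ belong to $K'$. By the claim, $k \leq 2N+1$. By \eqref{eq.local}, each $a_i$ lies in the finite set $\{a \in \Gamma \mid a \cdot K \cap K \neq \emptyset\}$. This leaves finitely many possibilities for $g$.

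3.\ Let $D$ and $D'$ be among $B^-,D_1,\ldots,D_m$. Assume that $x \in D$ and $g \cdot x \in D'$. It suffices to show that $g \in \Gamma$. Both $x$ and $g \cdot x$ are regular on all cosets other than $\Gamma$. By the claim, $k \leq 1$. If $k = 1$, then \eqref{eq.local} gives $a_0 \cdot x^e \in B^{\eps_1}$ and $(g \cdot x)^e \in a_1 \cdot B^{-\eps_1}$. So $D$ or $D'$ meets a $\Gamma$-translate of $B^+$, contrary to our assumption.

4.\ Take $x$ with $x^t \in B^-$ and $x^{t^{-1}} \in B^+$ that is regular on all other cosets. Then $x$ belongs to a box. Assume that $g \cdot x \in S$. If $g$ does not end with $t^{-1}$, then $gt$ ends with $t$ and $x^t = (g \cdot x)^{gt} \in B^+$. If $g$ does not end with $t$, we similarly get $x^{t^{-1}} \in B^-$. Both are impossible.
\end{proof}

\subsection{The inductive construction}

A \emph{stage} consists of a finitely generated free group $\Gamma$, a proper profile $p$ and an independent family $\cB$ of boxes contained in $S$ such that $S \subset \Gamma \cdot \cB$. Each of the following operations turns a stage into a new stage.
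\begin{itemize}
\item \emph{Splitting.} Replace a member of $\cB$ by a partition of it into finitely many boxes.
\item \emph{Merging.} Given distinct $B^+,B^- \in \cB$, apply Lemma \ref{lem.glue} with $P^\pm = P(\,\cdot \mid B^\pm)$ and remove $B^+$ from $\cB$. The new generator maps $B^+$ onto $B^-$ and preserves the conditional measures.
\item \emph{Absorbing.} Let $D$ be a box that can be added to $\cB$ while keeping the family independent. Apply Lemma \ref{lem.glue} with $P^- = P(\,\cdot \mid B^-)$ for some $B^- \in \cB$, and with any $p^+$ for which $B^+ = D$. The family $\cB$ stays the same, and $D \subset \Gamma' \cdot S$.
\end{itemize}
If we absorb $D$ and $D_h = \{0,1\}$, we are free to choose $p^+(h) = \beta$ for any rational $\beta \in (0,1)$. Then $p(t^j h) = \beta$ for all $j \geq 1$.

We start with $\Gamma = \Z$, with $p$ the indicator function of $\{h \geq 0\}$ and with $\cB = \{S\}$. Here $S$ is a single point, all boxes are finite and their points have trivial stabilizer, so that $p$ is proper. Let $D$ be the box obtained from $S$ by setting $x_{-2} = 1$ and leaving $x_{-4}$ free. The word $10$ occurs zero times in the point of $S$, once in one point of $D$ and twice in the other. So $S$ and $D$ are independent. We absorb $D$ with $\beta = 1/2$ and call the result the \emph{initial stage}. From then on, $p$ takes the value $1/2$ infinitely often.

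\begin{lemma}\label{lem.tools}
Consider a stage obtained from the initial stage by finitely many operations. Each of the following can be achieved by finitely many absorptions.
\begin{enumerate}
\item A given box $K$ is contained in $\Gamma \cdot S$.
\item Given $B \in \cB$ and positive rationals $c_1,\ldots,c_m$ with sum $1$, there is a partition of $B$ into boxes $B^1,\ldots,B^m$ with $P(B^j \mid B) = c_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ Absorb, one by one, the boxes that Lemma \ref{lem.complete} adds to $\cB$. By point~3 of Lemma \ref{lem.glue}, the remaining ones stay independent of $\cB$ and of each other.

2.\ By point~4 of Lemma \ref{lem.glue} and by Lemma \ref{lem.complete}, there is always a box $D$ that can be absorbed. Since $p$ takes the value $1/2$ infinitely often, $D_h = \{0,1\}$ for some $h$. We can thus arrange that $p$ takes each of the values $\beta_j = c_j/(c_j + \cdots + c_m)$, $j < m$, infinitely often. Pick distinct $h_1,\ldots,h_{m-1}$ with $p(h_j) = \beta_j$ and $B_{h_j} = \{0,1\}$. For $j < m$, let $B^j$ consist of the $x \in B$ for which $j$ is the first index with $x_{h_j} = 1$. Let $B^m$ be the rest of $B$.
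\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.bratteli}]
Given integers $k_n$, we \emph{enlarge} the diagram by replacing each edge $f \in E_n$ with $k_n$ parallel edges $(f,i)$ of probability $q(f)/k_n$. The tail relation of the enlarged diagram is $\cT \times \cT_0$. For a finite path $\gamma$ in the enlarged diagram, we write $r(\gamma)$ for its last vertex and $q(\gamma)$ for its probability.

We inductively choose $k_n$ and a stage with group $\Gamma_n$ and family $\{B_v \mid v \in V_n\}$. For each path $\gamma$ of length $n$, we also choose $g_\gamma \in \Gamma_n$, in such a way that the following holds.
\begin{itemize}
\item[$(\ast)$] The boxes $S_\gamma = g_\gamma^{-1} \cdot B_{r(\gamma)}$ form a partition of $S$. We have $P(S_\gamma) = q(\gamma)$, and $g_\gamma$ maps $P(\,\cdot \mid S_\gamma)$ to $P(\,\cdot \mid B_{r(\gamma)})$.
\end{itemize}
For $n = 0$, we take the initial stage and $g_\emptyset = e$. Let $n \geq 1$ and denote by $A_n \subset \Gamma_{n-1}$ the set of words of length at most $n$. We proceed in three steps.

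\emph{Step 1.} Let $K_n$ be the box with sides $\{0,1\}$ on $A_n$ and sides $S_h$ elsewhere. By Lemma \ref{lem.tools}, we arrange that $K_n$ is covered by translates of $S$.

\emph{Step 2.} Let $A$ be the union of the sets $g_\gamma A_n$ over all paths $\gamma$ of length $n-1$. Split each $B_v$, $v \in V_{n-1}$, into boxes $B_{v,\alpha}$ according to the restriction $\alpha$ of $x$ to $A$. The numbers $P(B_{v,\alpha} \mid B_v)$ are positive and rational. Choose $k_n \geq 2$ to be a common denominator. For each $v$, partition $\{1,\ldots,k_n\}$ into sets $I_{v,\alpha}$ of cardinality $k_n \, P(B_{v,\alpha} \mid B_v)$. Using Lemma \ref{lem.tools}, split $B_{v,\alpha}$ into boxes $B_{(f,i)}$ of conditional probability $q(f)/|I_{v,\alpha}|$, where $s(f) = v$ and $i \in I_{v,\alpha}$. The family now consists of one box $B_b$ for each edge $b = (f,i)$ at level $n$ of the enlarged diagram, and $P(B_b \mid B_{s(f)}) = q(f)/k_n$.

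\emph{Step 3.} For each $w \in V_n$, select one edge with range $w$ and call its box $B_w$. Merge into $B_w$ all other boxes $B_b$ with $r(b) = w$. This gives elements $t_b$ that map $B_b$ onto $B_{r(b)}$ and preserve the conditional measures, where $t_b = e$ for the selected edges. Let $\Gamma_n$ be the resulting group and put $g_{\gamma b} = t_b g_\gamma$. Then $S_{\gamma b} = g_\gamma^{-1} \cdot B_b$ and $(\ast)$ holds again. By our choice of $A$, the restriction of $x$ to $A_n$ is constant on $S_{\gamma b}$.

Since $k_n \geq 2$, at least one generator is added for every $n$. So $G = \bigcup_n \Gamma_n$ is isomorphic with $\F_\infty$ and the sets $A_n$ increase to $G$. We obtain a function $p$ on $G$ with $p(gl) = p(l)$ for all $g \in \Gamma_n$ and $l \in G \setminus \Gamma_n$. So $p$ is a profile on $G$, and all statements about $\Gamma_n$ and its boxes remain valid in $X = \{0,1\}^G$.

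Define $\pi(x)$, for $x \in S$, as the infinite path whose initial segments $\gamma$ satisfy $x \in S_\gamma$. The map $\pi$ is injective because the sets $A_n$ exhaust $G$, and it is surjective by compactness. By $(\ast)$, it maps $P$ to the Markov measure. When $x \in S_\gamma$, the edges of $\pi(x)$ that come after $\gamma$ only depend on the point $g_\gamma \cdot x \in B_{r(\gamma)}$.

We check that $\pi$ is an orbit equivalence. Let $x, x' \in S$ with $x' = g \cdot x$ and $g \in \Gamma_n$. Take paths $\gamma,\gamma'$ of length $n$ with $x \in S_\gamma$ and $x' \in S_{\gamma'}$. Since $\{B_v \mid v \in V_n\}$ is independent for $\Gamma_n$, we get $r(\gamma) = r(\gamma')$ and $g_\gamma \cdot x = g_{\gamma'} \cdot x'$. So $\pi(x)$ and $\pi(x')$ are tail equivalent. Conversely, let $\pi(x) = \gamma y$ and $\pi(x') = \gamma' y$, where $\gamma$ and $\gamma'$ have the same length and range. The point $g_{\gamma'}^{-1} g_\gamma \cdot x$ belongs to $S_{\gamma'}$ and is mapped to $\gamma' y$. So it equals $x'$.

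It remains to replace the Dirac marginals by measures of full support. Put $\mu_g(1) = p(g)$ if $0 < p(g) < 1$. For the other $g$, choose $\mu_g(1) \in (0,1)$ such that $\sum_g |\mu_g(1) - p(g)| < +\infty$. The squared Hellinger distances between the marginals of $\mu = \prod_g \mu_g$ and those of $P$ are summable. Since $p$ is a profile, \eqref{eq.energy} holds and $G \actson (X,\mu)$ is nonsingular. The measure $\mu$ is nonatomic because $p$ takes the value $1/2$ infinitely often. We have $\mu(S) > 0$ and $\mu(\,\cdot \mid S) = P$. By the Borel-Cantelli lemma, a.e.\ $x \in X$ satisfies $x_h \in S_h$ for all but finitely many $h$, and thus belongs to some $K_n$. By Step~1, the set $G \cdot S$ is conull.
\end{proof}

\subsection{Proofs of Theorems \ref{thmB} and \ref{thmC}}

The actions given by Theorem \ref{thm.bratteli} are essentially free. They are conservative, because $\cT_0$ is measure preserving with infinite classes, so that $S \subset \cC$. Their orbit equivalence relations are hyperfinite, because this is true for the restriction to $S$ and $G \cdot S$ is conull.

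\begin{proof}[Proof of Theorem \ref{thmB}]
We first realize the given flow as the associated flow of an ergodic tail relation $\cT$. For the translation flow $\R \actson \R$, we take the diagram with a single path. Every other ergodic flow is the associated flow of an ergodic nonsingular transformation of type III \cite{Kri76}. By \cite{DH03}, each such transformation is orbit equivalent with a Markov odometer, that is, with the tail relation of a Bratteli diagram equipped with a Markov measure. Replace $q$ by rational transition probabilities $q'$ with $|\log(q'/q)| \leq 2^{-n}$ on $E_n$. This does not change the measure class.

Now apply Theorem \ref{thm.bratteli}. Ergodicity and the associated flow are not affected by taking the product with the ergodic measure preserving relation $\cT_0$, nor by restricting to a set that meets a.e.\ orbit. So the Bernoulli action is ergodic and has the required associated flow.

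The crossed product is an injective factor with the given flow of weights. It is not of type~I, since $\mu$ is nonatomic. It is not of type II$_1$, since a free pmp action of a nonamenable group is never hyperfinite. By \cite{Con76,Kri76,Haa87}, injective factors with separable predual of type II$_\infty$ or III are determined by their flow of weights. This proves the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Apply Theorem \ref{thm.bratteli} to the binary tree, with $V_n = \{0,1\}^n$ and all transition probabilities equal to $1/2$. Then $\cT$ is the trivial equivalence relation on a nonatomic probability space. That space is the space of ergodic components of $\cT \times \cT_0$, and hence of the conservative Bernoulli action.
\end{proof}

\end{document}
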